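\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\pw}{\operatorname{pw}}
\newcommand{\Basin}{\operatorname{Basin}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\PH}{\mathcal{PH}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\jet}{\mathbf j}
\newcommand{\eps}{\varepsilon}

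\begin{document}
\title{Physical measures for an open and dense set of partially hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider diffeomorphisms with an attracting set carrying a dominated splitting $E^u\oplus E^{cs}$, where $E^u\ne0$ is uniformly expanding and nothing is assumed about $E^{cs}$. In a $C^1$-open and dense subset of this class, every $C^{1+\alpha}$ diffeomorphism has finitely many ergodic SRB measures on the attracting set. They are hyperbolic, and their basins have full volume in the topological basin. This proves the finiteness and basin covering parts of Palis' conjecture for partially hyperbolic attracting sets in the $C^1$ topology. We also show that, for a $C^\infty$-generic diffeomorphism of the class, every Gibbs $u$-state is an SRB measure.

The proofs use perturbations chosen independently in many small cells. We show that all Gibbs $u$-states of one such perturbation have the statistics of a noise that is renewed at each iterate.
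\end{abstract}

\section{Introduction}

Let $f$ be a diffeomorphism of a closed Riemannian manifold $M$. One would like to know which invariant measures describe an orbit whose initial point is drawn from the volume $\Leb$. Let $\pw(x)$ be the set of limit points of the empirical measures $\frac1n\sum_{j<n}\delta_{f^jx}$, and put
\[
\Basin(\mu)=\{x\in M:\pw(x)=\{\mu\}\}.
\]
When this set has positive volume, $\mu$ is \emph{physical}. Most known physical measures are \emph{SRB measures}: they have a positive Lyapunov exponent almost everywhere and absolutely continuous conditional measures on Pesin unstable manifolds. Palis \cite{Palis} conjectured that every diffeomorphism can be approximated by one with finitely many physical measures whose basins cover almost every point.

For partially hyperbolic systems, this conclusion has been obtained under conditions on the center exponents of the Gibbs $u$-states of Pesin and Sinai \cite{PS}. The mostly contracting and mostly expanding cases go back to \cite{BV,ABV}. Burguet \cite{Burguet} treated centers that split into lines, assuming that all ergodic SRB measures are hyperbolic. Cao and Mi \cite{CM} allow a dominated splitting of the center into subbundles of any dimension. They require each subbundle to be \emph{$u$-definite}: along it, the exponents of each ergodic Gibbs $u$-state have one strict sign. Carrasco, Obata, Saghin and Yang \cite{COSY} handle two-dimensional centers that expand on average, under bunching and gap conditions.

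Some restriction is necessary, since the product of an Anosov diffeomorphism with the identity has no physical measure. Results for typical systems have so far concerned particular classes, such as partially hyperbolic surface endomorphisms \cite{Tsujii}, systems with circles as center leaves \cite{VY}, and perturbations of time-one maps of certain Anosov flows \cite{TZ}. We show that on an open and dense set both the sign condition and the splitting of the center can be dropped.

\medskip
Fix a nonempty open set $U\subset M$, possibly $U=M$, and an integer $u\ge1$. Let $\PH$ be the set of $C^1$ diffeomorphisms $f$ such that $f(\overline U)\subset U$ and the attracting set $\Lambda_f=\bigcap_{n\ge0}f^n(U)$ has a dominated splitting
\[
T_{\Lambda_f}M=E^u\oplus E^{cs},
\]
with $E^u$ uniformly expanding of dimension $u$. This set is open in the $C^1$ topology. The topological basin is $B(\Lambda_f)=\bigcup_{n\ge0}f^{-n}(U)$.

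\begin{maintheorem}\label{thm:A}
There is a $C^1$-open and dense set $\mathcal O\subset\PH$ with the following property. If $f\in\mathcal O$ is $C^{1+\alpha}$ for some $\alpha>0$, then $\Lambda_f$ supports finitely many ergodic SRB measures $\mu_1,\dots,\mu_s$. They are hyperbolic and physical, and
\[
\Leb\Bigl(B(\Lambda_f)\setminus\bigcup_{l=1}^s\Basin(\mu_l)\Bigr)=0.
\]
Moreover, every ergodic Gibbs $u$-state of $f$ is hyperbolic, and $s$ is locally constant.
\end{maintheorem}

To our knowledge, this is new even for three-dimensional manifolds with a one-dimensional center. When the center splits into lines, it shows that the hypotheses of \cite{Burguet} and \cite{CM} hold on an open and dense set. Those results also apply to individual maps outside $\mathcal O$, about which Theorem~\ref{thm:A} says nothing. Density is obtained only in the $C^1$ topology.

We derive Theorem~\ref{thm:A} from a description of $C^1$-generic maps, for which Gibbs $u$-states are defined by an entropy formula (see \S\ref{ss:gibbs}). Call an ergodic measure \emph{dominated hyperbolic} if its support has a dominated splitting $E\oplus F$ with only positive exponents along $E$ and only negative exponents along $F$. A \emph{quasi-attractor} is a chain recurrence class with arbitrarily small trapping neighborhoods.

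\begin{maintheorem}\label{thm:B}
Every $f$ in a $C^1$-residual subset of $\PH$ has finitely many ergodic Gibbs $u$-states. They are dominated hyperbolic and physical, and their basins cover almost every point of $B(\Lambda_f)$. Their supports are pairwise disjoint and are exactly the quasi-attractors contained in $\Lambda_f$.
\end{maintheorem}

For hyperbolic attractors, generic existence and uniqueness of the physical measure is due to Qiu \cite{Qiu}. For a one-dimensional center, generic finiteness of quasi-attractors was proved by Crovisier, Potrie and Sambarino \cite{CPS}; see also \cite{CP}. One step of our proof works in the smooth topology.

\begin{maintheorem}\label{thm:C}
There is a $C^\infty$-residual subset $\cR^\infty$ of $\PH\cap\operatorname{Diff}^\infty(M)$ such that every Gibbs $u$-state of every $f\in\cR^\infty$ is an SRB measure. In particular, every $f\in\cR^\infty$ has an SRB measure.
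\end{maintheorem}

For special classes of systems, measure rigidity gives this conclusion under explicit conditions; see \cite{Katz,ALOS,COP}. Theorem~\ref{thm:C} is only generic, but it needs no assumption on the center.

The main new tool is Theorem~\ref{thm:cells}. We perturb $f$ at random, independently in cells of size $\delta$, and iterate the resulting single diffeomorphism. An unstable plaque soon crosses a very large number of cells, while the plaque itself can be described with little information. As a result, with high probability, \emph{all} Gibbs $u$-states behave as if the perturbation were drawn again at each iterate.

This gives Theorem~\ref{thm:C} when combined with Yomdin's estimates, which Cowieson and Young \cite{CY} used in a similar way for zero-noise limits. It also lets us transfer expansion from one bundle to another, as Shub--Wilkinson \cite{SW} and Baraviera--Bonatti \cite{BB} did for a preserved volume. To reduce to bundles with a single exponent we adapt the method of Bochi and Viana \cite{BoV,Bochi}. Perturbations of these two kinds were combined in the conservative setting by Avila, Crovisier and Wilkinson \cite{ACW}. Following SRB measures by means of periodic orbits is an idea of \cite{HHTU,DVY}.

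\medskip
Section~\ref{sec:prelim} collects facts on Gibbs $u$-states and hyperbolic measures. In Section~\ref{sec:AB} we obtain Theorem~\ref{thm:A} from Theorem~\ref{thm:B}. Section~\ref{sec:cells} studies perturbations with independent cells and proves Theorem~\ref{thm:C}. Section~\ref{sec:equal} shows how to bring exponents closer together. Theorem~\ref{thm:B} is proved in Section~\ref{sec:B}, and Section~\ref{sec:final} records consequences and limitations.

\section{Preliminaries}\label{sec:prelim}

We write $\mm(A)=\|A^{-1}\|^{-1}$ and $S_n\psi=\sum_{j<n}\psi\circ f^j$. For a sequence of maps, $g^{(j)}=g_j\circ\dots\circ g_1$. The letters $C,c$ denote positive constants that may change from line to line. For a bundle $E$ of a dominated splitting, $\lambda_E^-(\nu)$ and $\lambda_E^+(\nu)$ are the integrated smallest and largest exponents along $E$. They are respectively lower and upper semicontinuous in $(f,\nu)$.

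\subsection{Cones and chain classes}

All our statements are local in $f$. After shrinking $U$ and adapting the metric, we may work in a small $C^1$-neighborhood $\cU_0$ of a given map, with a thin cone field around $E^u$ defined near $\overline U$. A \emph{cone disk} is a $u$-dimensional $C^1$ disk tangent to this cone field. We may assume that there are $\lambda>1$ and $\rho>0$ such that each $g\in\cU_0$ strictly preserves the cone field and expands its vectors by at least $\lambda$, and such that on every cone disk $D$ of radius at most $4\rho$,
\begin{equation}\label{eq:standard}
d_D\le\sqrt\lambda\,d,\qquad \operatorname{osc}_D\log\Jac(Dg|_{TD})\le\tfrac14\log\lambda .
\end{equation}
A \emph{plaque} is the ball of radius $\rho$ about the center of a cone disk of radius $2\rho$.

For $f\in\cU_0$, the bundle $E^{cs}$ extends to a continuous $Df$-invariant bundle on $\overline U$, transverse to the cone field. For a $u$-plane $P$ in the cone, let $J(g,P)$ be the Jacobian of $Dg|_P$ when volumes are measured after projection to $TM/E^{cs}$. Then $J(f,P)$ depends only on the base point of $P$. Put
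\[
d_*(g,f)=d_{C^0}(g,f)+\sup_P|\log J(g,P)-\log J(f,P)|.
\]
Convergence $g\to f$ in $C^1$ implies $d_*(g,f)\to0$.

For compact $X\subset\overline U$, let $X_f$ be the maximal $f$-invariant subset of $X$. Fix a countable family $\mathcal X$ of compact subsets of $U$ containing a neighborhood basis of every compact subset of $U$.

We use two facts from Conley's theory. Inside the chain recurrent set, each chain class has arbitrarily small neighborhoods that are open, closed and unions of classes. If $g_j\to f$ in $C^0$ and $\nu_j$ is ergodic for $g_j$, then any Hausdorff limit of $\supp\nu_j$ lies in one chain class of $f$. We also need standard consequences of the connecting lemma for pseudo-orbits \cite{BC,ABCDW}.

\begin{proposition}\label{prop:BC}
For a $C^1$-generic diffeomorphism and hyperbolic periodic orbits $p,q$:
\begin{enumerate}[\rm(i)]
\item $\overline{W^u(p)}$ has arbitrarily small trapping neighborhoods;
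\item if $p,q$ lie in one chain class and $\dim W^u(q)\ge\dim W^u(p)$, then $W^u(q)$ has a transverse intersection with $W^s(p)$.
\end{enumerate}
\end{proposition}

\subsection{Gibbs $u$-states}\label{ss:gibbs}

Let $f\in\PH$ and let $\nu$ be an invariant probability on $\Lambda_f$. Its unstable entropy is $h^u_\nu=H_\nu(f^{-1}\xi\mid\xi)$, where $\xi$ is an increasing measurable partition with small atoms, subordinate to the strong unstable lamination. Following \cite{CYZ,HYY}, we call $\nu$ a \emph{Gibbs $u$-state}, or simply a \emph{state}, if
\[
h^u_\nu=\int\log\Jac(Df|_{E^u})\,d\nu .
\]
Let $\cG(f)$ be the set of states and $\cG(f,X)$ the set of those supported in $X$. For $C^{1+\alpha}$ maps the states are the measures with absolutely continuous conditionals on strong unstable leaves. In that case their densities are given by the usual infinite product of Jacobians, and SRB measures on $\Lambda_f$ are states; see \cite{CYZ} and \cite[Chapter~11]{BDV}.

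\begin{proposition}[Crovisier--Yang--Zhang \cite{CYZ}]\label{prop:CYZ}
Let $f\in\PH$.
\begin{enumerate}[\rm(i)]
\item $\cG(f)$ is nonempty, compact and convex. Almost every ergodic component of a state is a state.
\item $\pw(x)\subset\cG(f)$ for Lebesgue almost every $x\in B(\Lambda_f)$.
\item Let $\psi$ be continuous, with $\int\psi\,d\nu<0$ for all $\nu\in\cG(f)$. There are $C,c>0$ such that $\Leb_D\{S_n\psi\ge0\}\le Ce^{-cn}$ for all $n$ and all cone disks $D$ of radius at most $4\rho$.
\end{enumerate}
\end{proposition}

Item (iii) is the large deviation theorem of \cite{CYZ} for disks. There the disks are small, close to $\Lambda_f$ and tangent to a suitable cone field. A bounded number of iterates reduces our statement to that case. We need a version that survives perturbation.

\begin{lemma}\label{lem:robust}
Let $f$ and $\psi$ be as in {\rm(iii)}. There are $s,c,\tau,C>0$ such that
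\[
\int_D\exp\Bigl(s\sum_{j<n}\psi\circ g^{(j)}\Bigr)d\Leb_D\le Ce^{-cn}
\]
for all $n$, all plaques $D$, and all $g_1,g_2,\ldots\in\cU_0$ with $d_*(g_j,f)<\tau$.
\end{lemma}

\begin{proof}
Apply (iii) to $\psi$ plus a small positive constant. For small $s$ this gives $c>0$ with $\int_{\widehat D}e^{sS_N\psi}\le Ce^{-2cN}$ for all $N$ and all cone disks $\widehat D$ of radius $2\rho$. Fix $N$ large and then $\tau$ small. The same bound then holds, with a larger $C$, for $\Psi=\sum_{j<N}\psi\circ g^{(j)}$ in place of $S_N\psi$.

Let $a_n$ be the supremum of the integrals in the statement. Given a plaque $D\subset\widehat D$, take a maximal $\rho$-separated subset of $g^{(N)}D$. The intrinsic $\rho$-balls $D_a$ about its points are plaques in $g^{(N)}\widehat D$. They cover $g^{(N)}D$, and the concentric balls $D_a'$ of half the radius are disjoint. Let $w$ be the density of $g^{(N)}_*(e^{s\Psi}\Leb_{\widehat D})$. By backward contraction and the definition of $d_*$, the oscillation of $\log w$ on $D_a$ is at most $o(N)+2\tau N+C\le cN$. Hence the integral over $D$ at time $N+n$ is at most
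\[
a_n\sum_a\sup_{D_a}w\le Ce^{cN}a_n\sum_a\int_{D_a'}w\le Ce^{-cN}a_n .
\]
So $a_{N+n}\le a_n/2$ if $N$ is large.
\end{proof}

The next statement extends the semicontinuity theorem of Yang \cite{Yang}.

\begin{corollary}\label{cor:usc}
If $g_j\in\cU_0$, $d_*(g_j,f)\to0$ and $\nu_j\in\cG(g_j)$, then every limit of $\nu_j$ belongs to $\cG(f)$.
\end{corollary}

\begin{proof}
Otherwise, by the Hahn--Banach theorem, there are $\psi$ as in (iii), a map $g$ with $d_*(g,f)<\tau$, and an ergodic $\nu\in\cG(g)$ with $\int\psi\,d\nu>0$. Let $\xi$ be a partition as above, and let $A_n(y)=g^{-n}(\xi(g^ny))\subset\xi(y)$. By Birkhoff's theorem and backward contraction, we have in $\nu$-probability
\[
-\tfrac1n\log\nu^\xi_y(A_n(y))\to h^u_\nu,\qquad
-\tfrac1n\log\Leb_{\xi(y)}(A_n(y))\to\int\log\Jac(Dg|_{E^u})\,d\nu .
\]
The two limits are equal. Also, with probability tending to one, $\sum_{j<n}\psi\circ g^j\ge0$ on all of $A_n(y)$. Summing over the sets $A_n(y)$ in a suitable atom of $\xi$, we find a plaque on which this sum is nonnegative on a set of volume $e^{-o(n)}$. This contradicts Lemma~\ref{lem:robust}.
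\end{proof}

\subsection{Hyperbolic measures}

A dominated hyperbolic measure $\mu$ of a $C^1$ diffeomorphism has stable and unstable manifolds almost everywhere. It is \emph{homoclinically related} to some hyperbolic periodic orbit $p$: for $\mu$-almost every $x$, the manifolds $W^u(x)$ and $W^s(x)$ have transverse intersections with $W^s(p)$ and $W^u(p)$ respectively. See \cite[\S8]{ABC} and \cite[Proposition~1.4]{Cro}. In particular, $p$ and $\supp\mu$ lie in one chain class. We write $p_g$ for the continuation of $p$.

The first lemma is the Hopf argument of \cite{HHTU}.

\begin{lemma}\label{lem:hopf}
Let $g$ be $C^{1+\alpha}$ and let $\mu$ be an ergodic hyperbolic SRB measure homoclinically related to $p$. Then $W^u(p)\subset\supp\mu$. If $\nu$ is an ergodic SRB measure and $W^u(x)$ meets $W^s(p)$ transversally for a set of $x$ of positive $\nu$-measure, then $\nu=\mu$.
\end{lemma}

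\begin{proof}
The conditional densities of an ergodic SRB measure are positive \cite{LY}. So a typical unstable manifold lies in the support, and almost all of its points lie in the basin. The inclination lemma gives the first assertion.

For the second, Fubini's theorem gives a disk of dimension $\dim W^u(p)$, inside a typical unstable manifold of $\nu$, that meets $W^s(p)$ transversally and has almost all of its points in $\Basin(\nu)$. Its iterates accumulate on $W^u(p)$. They therefore cross the stable manifolds of a set of $\mu$-generic points that has positive volume in an unstable manifold of $\mu$. By absolute continuity, the two basins intersect.
\end{proof}

In the next lemma the maps need not converge in $C^1$, and the weight $a$ may be arbitrarily small. The use of the maximal inequality follows \cite[\S4]{CM}; see also \cite{AV}.

\begin{lemma}\label{lem:crossing}
Let $\mu$ be dominated hyperbolic for $f$, with splitting $E\oplus F$ on $K=\supp\mu$, and homoclinically related to $p$. Let $\mathcal M\ni\mu$ be a compact set of invariant measures on $K$, closed under passing to almost every ergodic component, on which $\lambda_E^->0$. Then $f$ has a $C^1$-neighborhood $\cW$ with the following property.

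Let $g_j\in\cW$ tend to $f$ in $C^0$. Let $\nu_j$ be ergodic for $g_j$, with supports accumulating only on $K$. Suppose that $\nu_j\to\nu\in\mathcal M$ and that $\nu\ge a\mu$ for some $a>0$. Then, for large $j$, the exponents of $\nu_j$ along $E_{g_j}$ are positive, and the unstable manifolds of $\nu_j$ tangent to $E_{g_j}$ meet $W^s(p_{g_j})$ transversally.
\end{lemma}

\begin{proof}
By compactness and superadditivity, there are $N$ and $\chi,b>0$ such that $\psi=\frac1N\log\mm(Df^N|_E)-2\chi$ has integral at least $2b$ for every measure in $\mathcal M$. Extend $\psi$ continuously and put
\[
\cH_T(g)=\Bigl\{x:\sum_{i=1}^n\psi(g^{-i}x)>-T\text{ for all }n\ge1\Bigr\}.
\]
If $g$ is $C^1$-close to $f$ and the orbit of $x\in\cH_T(g)$ stays near $K$, then $\|Dg^{-n}|_{E_g(x)}\|\le C_Te^{-\chi n}$. Thus $x$ has a local unstable disk tangent to $E_g(x)$, of uniform size, depending continuously on $(g,x)$.

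Fix $T$ with $\mu(\cH_T(f))>0$. Choose $x_0\in\cH_T(f)$ in the support of $\mu|_{\cH_T(f)}$ such that a forward iterate of its disk meets $W^s(p)$ transversally. There are open neighborhoods $B$ of $x_0$ and $\cW$ of $f$ such that the same holds for all $g\in\cW$ and all $x\in B\cap\cH_T(g)$ with orbit near $K$. It remains to show that $\nu_j(B\cap\cH_T(g_j))>0$ for large $j$.

Put $3\eta=\nu(B\cap\cH_T(f))>0$. The Birkhoff averages of $\psi$ are at least $2b$ for $\nu$-almost every point. So there is $L$ such that $w=(2b-\frac1LS_L\psi)_+$ satisfies $\int w\,d\nu<b\eta/2$. By the maximal inequality, for large $j$, all backward $g_j$-averages of $w$ are at most $b/2$ outside a set of $\nu_j$-measure at most $\eta$. At such points
\[
\sum_{i=1}^n\psi(g_j^{-i}x)\ge bn-2L\|\psi\|_\infty,
\]
which is positive for $n>n_0$, with $n_0$ independent of $j$. The remaining conditions, namely $x\in B$ and the inequalities for $n\le n_0$, are open in $(g,x)$ for the $C^0$ topology. For large $j$ they hold on a set of $\nu_j$-measure greater than $2\eta$.
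\end{proof}

Applying the lemma to $f$ and $f^{-1}$ with $\mathcal M=\{\mu\}$ gives the following.

\begin{corollary}\label{cor:stable}
Let $\mu$ and $p$ be as above. If $g$ is $C^1$-close to $f$, then every ergodic measure of $g$ that is close to $\mu$ and supported near $\supp\mu$ is dominated hyperbolic for $E_g\oplus F_g$ and homoclinically related to $p_g$.
\end{corollary}

\section{Deduction of Theorem~\ref{thm:A} from Theorem~\ref{thm:B}}\label{sec:AB}

We use the following case of \cite[Theorem~B]{CM}. Let a $C^{1+\alpha}$ diffeomorphism have an attracting set with a dominated splitting $E\oplus F$. Consider the points $x$ of its topological basin for which some measure in $\pw(x)$ has, almost everywhere, only positive exponents along $E$ and only negative exponents along $F$. Then almost every such point lies in the basin of an ergodic hyperbolic SRB measure supported on the attracting set.

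\begin{proof}[Proof of Theorem~\ref{thm:A}]
It suffices to prove the conclusions on a neighborhood of each $f$ given by Theorem~\ref{thm:B}. Let $\mu_1,\dots,\mu_s$ be its ergodic states, homoclinically related to periodic orbits $p_1,\dots,p_s$. Choose small trapping neighborhoods $V_l$ of $\supp\mu_l$ with disjoint closures. Then $\cG(f,\overline{V_l})=\{\mu_l\}$.

Let $g$ be $C^1$-close to $f$. By Corollary~\ref{cor:usc}, every ergodic state of $g$ gives positive mass to some $V_l$. It is then supported in $V_l$ and, by the same corollary, close to $\mu_l$. By Corollary~\ref{cor:stable}, it is dominated hyperbolic for the continuation of the splitting of $\mu_l$, and it is homoclinically related to $p_{l,g}$.

Now let $g$ be $C^{1+\alpha}$. By Lemma~\ref{lem:hopf}, each $V_l$ carries at most one ergodic SRB measure. By Proposition~\ref{prop:CYZ}(ii), almost every point of $B(\Lambda_g)$ enters some $V_l$ and satisfies there the hypothesis of the criterion above. Hence each $V_l$ carries exactly one ergodic SRB measure, its basin has full volume in $V_l$, and the $s$ basins cover almost all of $B(\Lambda_g)$.
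\end{proof}

\section{Perturbations with independent cells}\label{sec:cells}

\subsection{Comparison with renewed noise}

For small $\delta>0$, let $Q$ be a maximal $\delta$-separated subset of $M$. Throughout this section,
\[
n=\lceil|\log\delta|^3\rceil .
\]
A \emph{cell perturbation} consists, for each small $\delta$, of a random $C^\infty$ diffeomorphism $g_\omega\in\cU_0$, depending on independent variables $\omega=(\omega_q)_{q\in Q}$, such that:
\begin{itemize}
\item[(C1)] $g_\omega(x)$ and $Dg_\omega(x)$ depend only on the $\omega_q$ with $d(q,x)<2\delta$;
\item[(C2)] $\|D^rg_\omega\|\le C_r\delta^{-2(r-1)}$ for all $r\ge1$, with $C_r$ independent of $\delta$ and $\omega$.
\end{itemize}
The \emph{jet} of an orbit is the sequence
\[
\jet(g_1,\dots,g_n;x)=\bigl(Dg_i(g^{(i-1)}x)\bigr)_{1\le i\le n}.
\]
Each entry includes its source and target points, and jets are compared in the supremum distance. We write $\jet(g;x)$ when all the maps equal $g$. Let $\omega^1,\omega^2,\dots$ be independent copies of $\omega$. An orbit of the sequence $g_{\omega^1},g_{\omega^2},\dots$ is called a \emph{renewed orbit}.

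\begin{theorem}\label{thm:cells}
Let $A_\delta$ be Borel sets of jets, let $B,c>0$, and let $A_\delta^+$ be the $e^{-Bn}$-neighborhood of $A_\delta$. Suppose that, for all small $\delta$ and all $x\in\overline U$,
\begin{equation}\label{eq:annealed}
\mathbb P\bigl(\jet(g_{\omega^1},\dots,g_{\omega^n};x)\in A_\delta^+\bigr)\le e^{-cn}.
\end{equation}
Then, for every $\theta>0$, with probability tending to one as $\delta\to0$,
\[
\nu\{x:\jet(g_\omega;x)\in A_\delta\}<\theta\qquad\text{for all }\nu\in\cG(g_\omega).
\]
\end{theorem}

Fix finitely many charts such that, for every $g\in\cU_0$, the set $\Lambda_g$ is covered by lamination boxes, one in each chart, whose unstable plaques are graphs over a fixed $u$-dimensional cube. Cut this cube into equal cubes of side comparable to $e^{-n}$. A \emph{small plaque} is the part of such a graph lying over one small cube. After an affine rescaling we regard it as a map $\gamma\colon[0,1]^u\to M$. Put $m=\lceil n/\log\lambda\rceil$.

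\begin{lemma}\label{lem:plaques}
The following hold for small $\delta$ and every $g=g_\omega$.
\begin{enumerate}[\rm(i)]
\item For each integer $K$ there is a set $\Gamma$ of at most $e^{C_Kn}$ continuous maps $[0,1]^u\to U$, independent of $\omega$, such that every small plaque is uniformly $e^{-Kn}$-close to an element of $\Gamma$.
\item If $\gamma$ is a small plaque, $j\ge m$, $0\le i<j$ and $z\in M$, then both sets
\[
\{t:d(g^j\gamma(t),z)\le5\delta\},\qquad\{t:d(g^j\gamma(t),g^i\gamma(t))\le5\delta\}
\]
have Lebesgue measure at most $C\delta^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If all lengths are multiplied by $\delta^{-2}$, condition (C2) says that the derivatives of $g$ of each order are bounded. The graph transform \cite{HPS} gives the same for its local strong unstable manifolds. In the original metric, their derivatives of order $r$ are therefore $O(\delta^{-2(r-1)})=e^{o(n)}$. In particular, $\log\Jac(Dg|_{E^u})$ is $C\delta^{-2}$-Lipschitz along leaves.

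A small plaque thus differs from its Taylor polynomial of degree $K$ by at most $e^{-(K+1)n+o(n)}$. The coefficients of this polynomial are bounded. Rounding them to multiples of $e^{-(K+1)n}$ proves (i).

For (ii), let $D$ be the image of $\gamma$ and let $Y\subset D$ be the image of either set. Suppose that two points of $g^jY$ are at leaf distance $r\le2\rho$. By \eqref{eq:standard} and backward contraction,
\[
r/\sqrt\lambda\le10\delta+r/\lambda,\qquad\text{so that}\qquad r\le C\delta .
\]
Take a maximal $2\rho$-separated subset of $g^jY$ for the leaf distance. The leaf balls of radius $C\delta$ about its points cover $g^jY$, and those of radius $\rho$ are disjoint. The preimages of the latter under $g^j$ have radius at most $\rho e^{-n}$, so their total volume is at most $C\Leb_D(D)$. On a leaf ball of radius $\rho$, the oscillation of $\log\Jac(Dg^{-j}|_{E^u})$ is at most
\[
\sum_{l\ge1}\min\bigl\{\tfrac14\log\lambda,\ C\delta^{-2}\lambda^{-l}\bigr\}\le\tfrac12|\log\delta|+C .
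\]
Hence $\Leb_D(Y)\le C\delta^u\delta^{-1/2}\Leb_D(D)$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cells}]
Choose $K$ so large that points at distance $e^{-Kn}$ have orbits and derivatives less than $e^{-Bn}$ apart during $m+n$ iterates of any $g_\omega$. This is possible because $m=O(n)$ and $\|D^2g_\omega\|=e^{o(n)}$. Take $\Gamma$ from Lemma~\ref{lem:plaques} and fix an integer $R>C_K/c$.

Given $y_1,\dots,y_R\in U$, order the points $g_\omega^jy_l$, for $1\le l\le R$ and $0\le j<m+n$, lexicographically in $(l,j)$. Call one of them \emph{fresh} if it is at distance more than $4\delta$ from all earlier ones. Let $\mathcal E(y_1,\dots,y_R)$ be the event that all points with $j\ge m$ are fresh and that $\jet(g_\omega;g_\omega^my_l)\in A_\delta^+$ for every $l$.

Compute the points in order, revealing at each one the variables named in (C1). Each point is determined by the variables revealed before it. At a fresh point the required variables are all new, so their conditional law is their original law. Thus, conditionally on the past, the orbit of $g_\omega^my_l$ can be coupled with a renewed orbit so that their jets agree until the first point that is not fresh. By \eqref{eq:annealed}, $\mathbb P(\mathcal E(y_1,\dots,y_R))\le e^{-cRn}$. Consequently the random variable
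\[
W(\omega)=\sum_{\tilde\gamma\in\Gamma}\Leb\bigl\{(t_1,\dots,t_R):\omega\in\mathcal E(\tilde\gamma(t_1),\dots,\tilde\gamma(t_R))\bigr\}
\]
has expectation at most $e^{(C_K-cR)n}$, which tends to zero.

Suppose that some state $\nu$ of $g=g_\omega$ gives mass at least $\theta$ to $\{\jet(g;\cdot)\in A_\delta\}$. By invariance, it gives the same mass to $Y=\{y:\jet(g;g^my)\in A_\delta\}$. The logarithms of its conditional densities are $C\delta^{-2}$-Lipschitz, hence almost constant on small plaques. So some small plaque $\gamma$ satisfies $\Leb\{t:\gamma(t)\in Y\}\ge\theta'$, where $\theta'>0$ depends only on $\theta$ and the number of charts.

Choose $t_1,\dots,t_R$ independently and uniformly. By Lemma~\ref{lem:plaques}(ii), outside a set of measure $CR^2(m+n)^2\delta^{1/2}=o(1)$, each point $g^j\gamma(t_l)$ with $j\ge m$ is more than $5\delta$ away from all earlier ones. Replacing $\gamma$ by its approximation in $\Gamma$, we get $W(\omega)\ge(\theta')^R-o(1)$. By Markov's inequality, the probability of this tends to zero.
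\end{proof}

\subsection{The perturbations}

Choose smooth functions $a_q\ge0$ supported in $B(q,2\delta)$, with $\sum_qa_q^2=1$ and $\|D^ra_q\|\le C_r\delta^{-r}$. Each point lies in a bounded number of their supports. Through the exponential chart at $q$, we view vectors at $q$ as vector fields near $q$, and covectors as functions. Let $v_q\in T_qM$ and $k_q\in T_q^*M$ have bounded norms, and let $\eps_q\ge0$ be small. For a $C^\infty$ map $f'\in\cU_0$, define
\begin{equation}\label{eq:noise}
g_\omega(x)=f'\bigl(\exp_xY_\omega(x)\bigr),\qquad
Y_\omega=\sum_qa_q\bigl(\eps_q\delta^2\sin(\delta^{-2}k_q+\theta_q)\,v_q+\sigma z_q\bigr).
\end{equation}
Here $\sigma=e^{-(\log\delta)^2}$, and $\omega_q=(\theta_q,z_q)$ is uniform in the product of $[0,2\pi]$ and the unit ball of $T_qM$. This is a cell perturbation, with three further properties.
\begin{itemize}
\item[(P1)] For each $x$, the law of $g_\omega(x)$ has density at most $C\sigma^{-\dim M}=e^{o(n)}$.
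\item[(P2)] The derivative of $x\mapsto\exp_xY_\omega(x)$ is $I+\sum_q\eps_qa_q\cos(\theta_q')\,v_q\otimes k_q+O(\delta)$. For each $x$, the phases $\theta_q'=\delta^{-2}k_q(x)+\theta_q$ are independent and uniform.
\item[(P3)] The law of $g_\omega(x)$ does not change if all $k_q$ are replaced by zero. The maps obtained in this way are $O(\delta)$-close to $f'$ in $C^1$.
\end{itemize}
Thus the derivative along a renewed orbit receives a noise of size $\eps_q$, while the orbit itself has the law of an orbit of a $C^1$-small random perturbation.

\subsection{Proof of Theorem~\ref{thm:C}}

Write $\|\wedge A\|=\max_k\|\wedge^kA\|$. The integrated sum of the positive exponents is
\[
\Sigma(f,\nu)=\inf_N\frac1N\int\log\|\wedge Df^N\|\,d\nu .
\]
By Corollary~\ref{cor:usc}, the compact set $\{(\nu,t):\nu\in\cG(f),\ 0\le t\le\Sigma(f,\nu)\}$ depends upper semicontinuously on $f$. Let $\cR^\infty$ be the residual set of its continuity points for the $C^\infty$ topology.

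Let $f\in\cR^\infty$, let $\nu$ be an ergodic state, and put $\Sigma=\Sigma(f,\nu)$. By Ruelle's inequality and \cite[Theorem~A]{LY}, it suffices to prove $h_\nu(f)\ge\Sigma$. Suppose instead that $h_\nu(f)<\Sigma-6\eta$ for some $\eta>0$. Use \eqref{eq:noise} with $f'=f$ and all $\eps_q=0$. Then $g_\omega\to f$ in $C^\infty$, uniformly in $\omega$.

Yomdin's bound on local volume growth \cite{Yomdin} gives $\rho_1,C>0$ with the following property. Let $g_1,\dots,g_n$ be any of the maps $g_\omega$, and let $W$ be a Borel set whose images $g^{(j)}W$, $0\le j<n$, have diameter less than $\rho_1$. Then $g^{(n)}(\Delta\cap W)$ has volume at most $Ce^{\eta n}$ for every affine disk $\Delta$, of any dimension, in a fixed finite atlas. This bound is proved by iterating a one-step reparametrization lemma, so it applies to compositions of different maps; compare \cite{CY}. Foliating the charts by coordinate planes gives
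\begin{equation}\label{eq:yomdin}
\int_W\|\wedge Dg^{(n)}\|\,d\Leb\le Ce^{\eta n}.
\end{equation}

Fix a finite partition $\mathcal P$ of diameter less than $\rho_1$ with $\nu(\partial\mathcal P)=0$, and $L$ with $H_\nu(\mathcal P^L)<L(h_\nu(f)+\eta/2)$. Let $\cV$ be a small neighborhood of $\nu$. If $\delta$ is small and the empirical measure of $(g^{(j)}x)_{j<n}$ lies in $\cV$, then the words of length $L$ occur in its $\mathcal P$-itinerary with frequencies close to their $\nu$-measures. By the usual count, there are at most $e^{n(h_\nu(f)+\eta)}$ such itineraries. By \eqref{eq:yomdin}, the points $x$ with empirical measure in $\cV$ and $\|\wedge Dg^{(n)}(x)\|\ge e^{n(\Sigma-3\eta)}$ therefore have volume at most $Ce^{-\eta n}$.

Let $A_\delta$ consist of the jets, with entries bounded as in $\cU_0$, whose empirical measure lies in a smaller neighborhood of $\nu$ and whose product $T$ satisfies $\|\wedge T\|\ge e^{n(\Sigma-\eta)}$. Apply the last estimate to $g_{\omega^2},\dots,g_{\omega^n}$, and (P1) to the first step. This gives \eqref{eq:annealed} for large $B$. By Theorem~\ref{thm:cells}, there are $\delta_j\to0$ and maps $g_j\to f$ in $C^\infty$ such that
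\begin{equation}\label{eq:rare}
\sup_{\nu'\in\cG(g_j)}\nu'\{\jet(g_j;\cdot)\in A_{\delta_j}\}\longrightarrow0 .
\end{equation}

Since $f\in\cR^\infty$, there are $\nu_j\in\cG(g_j)$ with $\nu_j\to\nu$ and $\Sigma(g_j,\nu_j)\to\Sigma$. Consider the law under $\nu_j$ of the empirical measure of length $n=n(\delta_j)$. Any limit of these laws is carried by $f$-invariant measures and has barycenter $\nu$. As $\nu$ is ergodic, the empirical measures converge to $\nu$ in probability. By subadditivity, the bounded variables $\frac1n\log\|\wedge Dg_j^n\|$ are then at most $\Sigma+o(1)$ with probability $1-o(1)$. Their means are at least $\Sigma(g_j,\nu_j)$, so they converge to $\Sigma$ in probability. This contradicts \eqref{eq:rare}. \qed

\subsection{Raising the Jacobian of a bundle}

Let $f\in\PH$, and let $K\subset\Lambda_f$ be a compact invariant set with a dominated splitting $E\oplus G\oplus F$, where only $F$ may be trivial. For $g$ near $f$ and a $g$-invariant measure $\nu$ supported near $K$, put
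\[
\kappa(g,\nu)=\int\log\Jac(Dg|_{G_g})\,d\nu .
\]

\begin{proposition}\label{prop:shift}
There are $\eps_0,C_0>0$ with the following property. Let $K$ be the disjoint union of compact invariant sets $K_1,\dots,K_s$, and let $0<\eps_l<\eps_0$. Then there are neighborhoods $N_l$ of $K_l$ and nonempty open sets $\cW_j\subset\PH$ such that, for every choice of $g_j\in\cW_j$:
\begin{enumerate}[\rm(i)]
\item $g_j\to f$ in $C^0$, and the $C^1$ distance from $g_j$ to $f$ is less than $C_0\max_l\eps_l$ on $M$ and less than $C_0\eps_l$ on $N_l$;
\item if $\nu_j\in\cG(g_j)$ and $\nu_j\to\nu$, then $\nu\in\cG(f)$;
\item if moreover the supports of $\nu_j$ accumulate only on $K_l$, then for large $j$,
\[
\eps_l^2/8\le\kappa(g_j,\nu_j)-\kappa(f,\nu)\le\eps_l^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Extend the splitting continuously near $K$. Take small neighborhoods $N_l\Subset N_l'\Subset N_l''$ of $K_l$, with the $N_l''$ disjoint. For $q\in N_l''$, set $\eps_q=\eps_l$ and choose unit vectors $e\in E(q)$ and $e'\in G(q)$. Let $v_q=e+e'$, and let $k_q$ be a covector of bounded norm with $k_q(e)=1$ and $k_q(e')=-1$. For all other $q$, set $\eps_q=0$. Define $g_\omega$ by \eqref{eq:noise}, with $f'$ smooth and very close to $f$ in $C^1$. The distance bounds in (i) follow from (P2).

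Let $\psi$ be as in Proposition~\ref{prop:CYZ}(iii), and let $b>0$ be so small that $\psi+2b$ has the same property. By (P3), (P1), Lemma~\ref{lem:robust} and Fubini's theorem, the sum of $\psi$ along a renewed orbit exceeds $-2bn$ with probability at most $e^{-cn}$, provided $f'$ is close enough to $f$. Apply Theorem~\ref{thm:cells} to the jets for which this sum is at least $-bn$. With probability tending to one, all states of $g_\omega$ then satisfy $\int\psi\,d\nu<0$. Since $\cG(f)$ is compact and convex, finitely many such conditions confine $\cG(g_\omega)$ to any prescribed neighborhood of $\cG(f)$.

Next, fix $l$ and write $\eps=\eps_l$. Let $E'$ be $E$ or $E\oplus G$, let $\pi$ be the projection onto $E'$ along the remaining bundles, and put $\varphi_{E'}=\log\Jac(Df|_{E'})$. Follow a renewed orbit $(x_i)$ while it stays in $N_l'$, and let $P_i$ be the image of $E'(x_0)$ at time $i$. Take $N_l'$, $d_{C^1}(f',f)$ and $\delta$ small in terms of $\eps$. By domination, $P_i$ then stays within $O(\eps)$ of $E'(x_i)$.

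Measure volumes on $P_i$ through $\pi$, and put $\iota=(\pi|_{P_i})^{-1}$. By (P2), the logarithmic Jacobian of the next step on $P_i$ is
\[
\varphi_{E'}(x_i)+\log\det\Bigl(I+\eps\sum_qa_q(x_i)\cos(\theta_q')\,(\pi v_q)\otimes(k_q\circ\iota)\Bigr)+O(\eps^3).
\]
Use $\log\det(I+\eps T)=\eps\operatorname{tr}T-\frac{\eps^2}2\operatorname{tr}T^2+O(\eps^3)$. The phases are independent of one another and of the past. So the middle term has conditional expectation
\[
-\frac{\eps^2}4\sum_qa_q(x_i)^2\,k_q(\iota\pi v_q)^2+O(\eps^3).
\]
Here $k_q(\iota\pi v_q)=1+O(\eps)$ if $E'=E$, and $k_q(\iota\pi v_q)=O(\eps)$ if $E'=E\oplus G$.

Put $\varphi=\varphi_{E\oplus G}-\varphi_E$, and consider
\[
\frac1n\Bigl(\log\Jac(Dg^{(n)}|_{(E\oplus G)(x_0)})-\log\Jac(Dg^{(n)}|_{E(x_0)})-\sum_{i<n}\varphi(x_i)\Bigr).
\]
Let $\eps_0$ be small. By Azuma's inequality, the probability that the orbit stays in $N_l'$ and this quantity differs from $\eps^2/4$ by more than $\eps^2/30$ is at most $e^{-cn}$. Apply Theorem~\ref{thm:cells} to the jets that stay in $\overline{N_l}$ and have deviation at least $\eps^2/20$. For a single map $g$ and a $g$-invariant measure $\nu$ supported in $\overline{N_l}$, the quantity above is bounded and has integral $\kappa(g,\nu)-\int\varphi\,d\nu+O(1/n)$. Hence, with probability tending to one,
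\[
\Bigl|\kappa(g_\omega,\nu)-\int\varphi\,d\nu-\frac{\eps^2}4\Bigr|<\frac{\eps^2}{10}\qquad\text{for all }\nu\in\cG(g_\omega,\overline{N_l}).
\]
For $f$-invariant measures on $K$ we have $\int\varphi\,d\nu=\kappa(f,\nu)$.

We may therefore choose a map within $1/j$ of $f$ in $C^0$, with all states within $1/j$ of $\cG(f)$, that satisfies the last inequality for every $l$. By Corollary~\ref{cor:usc}, these conditions persist on a $C^1$-neighborhood $\cW_j$ of that map.
\end{proof}

\section{Equalizing Lyapunov exponents}\label{sec:equal}

Fix $X\in\mathcal X$ and a small open set $\cU\subset\cU_0$ such that, for $g\in\cU$, the set $X_g$ has a dominated splitting
\begin{equation}\label{eq:type}
E^u\oplus G_1\oplus\dots\oplus G_k
\end{equation}
with fixed dimensions and uniform constants. Let $G=G_i$ have dimension $r\ge2$. As in \cite{Bochi}, we measure the spread of its exponents by
\[
\zeta(A)=\sum_{p=1}^{r-1}\Bigl(\log\|\wedge^pA\|-\frac pr\log\Jac A\Bigr),\qquad
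Z(g,\nu)=\inf_N\frac1N\int\zeta(Dg^N|_G)\,d\nu .
\]
The function $\zeta$ is nonnegative and subadditive, and $Z$ is upper semicontinuous. For ergodic $\nu$, it vanishes exactly when $\nu$ has a single exponent along $G$.

We say that $G$ is \emph{$\ell$-split} over an invariant set if $G=G^+\oplus G^-$ there, with nonzero invariant subbundles of constant dimension satisfying $\|Dg^\ell|_{G^-}\|\le\frac12\mm(Dg^\ell|_{G^+})$. This property passes to closures and to limits.

\begin{proposition}\label{prop:lower}
There are $C_1,c_1>0$, and for each small $\eps>0$ an integer $\ell$, with the following property. Let $f$ be a $C^\infty$ map whose $C_1\eps$-neighborhood lies in $\cU$. Let $Y\subset X$ be compact and let $\Phi>0$. Assume that $Z(f,\nu)<\Phi$ for all $\nu\in\cG(f,Y)$, and that $G$ is not $\ell$-split over the support of any ergodic $\nu\in\cG(f,Y)$. Then there is $g$ with $d_{C^1}(g,f)<C_1\eps$ and
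\[
Z(g,\nu)\le(1-c_1)\Phi\qquad\text{for all }\nu\in\cG(g,Y).
\]
One can take $g$ arbitrarily $C^0$-close to $f$ and equal to $f$ outside any given neighborhood of $Y$.
\end{proposition}

It is essential that $c_1$ does not depend on $\eps$. As in \cite{BoV}, we send a fast direction to a slow one in the middle of a long orbit segment. Our perturbation moves points along $E^{cs}$, so that the states of $g$ stay close to those of $f$.

\subsection{Rank-one perturbations}

Let $A_j\colon V_j\to V_{j+1}$, $j\in\mathbb Z$, be isomorphisms of Euclidean spaces with $\|A_j^{\pm1}\|\le L_0$. A covector $k_0$ on $V_0$ is transported by $k_{j+1}=k_j\circ A_j^{-1}$. An \emph{$(\eps,m)$-perturbation} at time $0$ consists of $k_0\ne0$ and vectors $v_j\in V_j$, $0\le j<m$, such that
\begin{equation}\label{eq:rankone}
|v_j|\,|k_j|\le\eps,\qquad 0<\prod_{i=0}^{j}(1+k_i(v_i))\le2 .
\end{equation}
Its \emph{product} is $T=A_{m-1}(I+v_{m-1}\otimes k_{m-1})\cdots A_0(I+v_0\otimes k_0)$. We may always normalize $|k_0|=1$.

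\begin{lemma}\label{lem:linear}
Given $L_0$ and $0<\eps<1$, there are $m$ and $\ell$ such that every invariant splitting $V_j=V_j^+\oplus V_j^-$ into nonzero subspaces satisfies one of the following. Either it is $\ell$-split, or, after a shift of time, some $(\eps,m)$-perturbation has $T(V_0^+)\cap V_m^-\ne0$.
\end{lemma}

\begin{proof}
Put $b=\eps^2/6$ and $m=2+\lceil b^{-2}\rceil$. Suppose first that at some time, say $0$, there are unit vectors $e^\pm\in V_0^\pm$ with $|e^+-e^-|\le\eps$. Then take $k_0=\langle e^+,\cdot\rangle$, $v_0=e^--e^+$, and all other $v_j=0$.

Otherwise the projections of the splitting always have norm at most $2/\eps$. Consider nonzero transported covectors $\alpha_j$ vanishing on $V_j^-$ and $\beta_j$ vanishing on $V_j^+$. Their norms are within a factor $2/\eps$ of the norms of their restrictions to $V_j^+$ and $V_j^-$. Suppose that, for all such covectors and from every starting time, the ratio $|\alpha_j|/|\beta_j|$ is halved within $m$ steps. Then it decays at a uniform exponential rate, and the splitting is $\ell$-split for some $\ell=\ell(\eps,L_0)$.

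In the remaining case we may assume that $|\alpha_0|=|\beta_0|=1$ and $|\alpha_j|\ge|\beta_j|/2$ for $0\le j<m$. Put $k_j=\alpha_j+\beta_j$, so that $|k_j|\le3|\alpha_j|$. The first condition in \eqref{eq:rankone} allows us to choose $v_0\in V_0^-$ with $\beta_0(v_0)=b$. For $j\ge1$, it allows $v_j\in V_j^+$ with $\alpha_j(v_j)=-t_j$, for any $t_j\in[0,b]$.

Take $w_0\in V_0^+$ with $\alpha_0(w_0)=1$. Let $w_j$ be its perturbed images and put $a_j=\alpha_j(w_j)$. Then $a_1=1$, and for $j\ge1$,
\[
\beta_j(w_j)=b,\qquad a_{j+1}=a_j-(a_j+b)t_j .
\]
While $a_j\ge0$, it can be decreased by any amount up to $b^2$. So we can arrange $a_j\ge0$ for all $j$ and $a_m=0$. The products in \eqref{eq:rankone} equal $k_{j+1}(w_{j+1})=a_{j+1}+b\in(0,2]$.

Vectors of $V_0^+\cap\ker\alpha_0$ are not affected by the perturbation. Hence $\alpha_m$ vanishes on $T(V_0^+)$. It also vanishes on $V_m^-$. These subspaces have complementary dimensions and lie in one hyperplane, so they intersect nontrivially.
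\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

Take $m$ and $\ell$ from Lemma~\ref{lem:linear}. For $g\in\cU$, put $z_g=\frac1L\zeta(Dg^L|_G)$. By compactness and subadditivity, we can choose $L$ so that $z=z_f$ satisfies $\int z\,d\nu<\Phi$ on $\cG(f,Y)$. Extend $z$ continuously. Subadditivity also gives
\begin{equation}\label{eq:subadd}
\zeta(Dg^N|_{G(x)})\le\sum_{j<N}z_g(g^jx)+CL .
\end{equation}
Put $\beta=\Phi/(10r^3)$, and fix an integer $n_0$ that is large in terms of $m$, $L$ and $\Phi$.

\paragraph{Good segments.}
Consider a segment of $N=2n+m$ distinct points $x,\dots,f^{N-1}x$ in $Y_f$, with $n\ge n_0$. Call it \emph{good} if the cocycle $Df|_G$ has an $(\eps,m)$-perturbation at $f^nx$ whose product $T$ satisfies
\begin{equation}\label{eq:good}
\zeta\bigl(Df^n|_G\circ T\circ Df^n|_{G(x)}\bigr)<S_Nz(x)-\beta N .
\end{equation}
We claim that if $\xi\in\cG(f,Y)$ is ergodic and $\int z\,d\xi\ge\Phi/2$, then $\xi$-almost every point lies in a good segment. Note that $\xi$ has positive entropy, hence no atoms. If $Z(f,\xi)\le\Phi/4$, the zero perturbation works for large $n$.

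Otherwise, for some $p$, the $p$th and $(p+1)$st exponents along $G$ differ by $\Delta\ge\Phi/(4r^3)$. Let $G^+\oplus G^-$ be the corresponding Oseledets splitting. It is not $\ell$-split along a typical orbit. So Lemma~\ref{lem:linear} gives a point $y$ of that orbit and a product $T$ with $T(G^+_y)\cap G^-_{f^my}\ne0$. Keep $y$ and $T$ fixed, put $x=f^{-n}y$, and let $n\to\infty$.

The top Oseledets line of $\wedge^pG$ is $\wedge^pG^+$, and $\wedge^pT$ sends it into the sum of the other Oseledets spaces. Each Oseledets component at $x$ thus loses a factor $e^{-n\Delta}$, relative to the top rate, on at least one half of the segment. The angles between these components are subexponential. Therefore the left side of \eqref{eq:good} is at most $2nZ(f,\xi)-n\Delta+o(n)$. Since $\int z\,d\xi\ge Z(f,\xi)$, the claim follows.

\paragraph{Towers.}
For each good segment, normalize $|k_0|=1$ and choose a smooth function $\vartheta$ near $y=f^nx$ as follows. The differential $d\vartheta_y$ equals $k_0$ on $G$, has norm one on $E^u$, and vanishes on the other bundles of \eqref{eq:type}. By domination, $|d(\vartheta\circ f^{-j})|\le C|k_j|$ at $f^jy$. Extend each $v_j$ to a continuous vector field near $f^jy$, tangent to $E^{cs}$ everywhere and to $G$ on $X_f$.

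Let $P$ be a small open coordinate cube about $x$ with faces transverse to $E^u$. Since $f$ is smooth, $\partial P$ is null for all states of $f$. We take $P$ so small that $P,\dots,f^{N-1}P$ are disjoint and lie in the given neighborhood of $Y$. We also require that \eqref{eq:good} hold on $\overline P\cap X_f$, and that the bounds above and in \eqref{eq:rankone} persist up to a factor $1.1$.

Let $\cG'=\{\nu\in\cG(f,Y):\int z\,d\nu\ge0.9\,\Phi\}$. For $\nu\in\cG'$, the ergodic components with $\int z\,d\xi\ge\Phi/2$ have total weight at least $0.8$. By the claim and compactness, finitely many towers, with bases $P_a$ and heights $N_a=2n_a+m$, cover mass more than $3/4$ for every $\nu\in\cG'$.

Order them by decreasing height. Inductively, let $B_a$ be the set of points of $P_a$ whose segment of length $N_a$ avoids the towers over the $B_b$ with $b<a$. The resulting towers are disjoint. A discarded segment is contained in $\bigcup_{-N_b\le j<2N_b}f^jB_b$ for some $b<a$. Hence $\sum_aN_a\nu(B_a)>1/4$ on $\cG'$. All boundaries are null, so we may replace each $B_a$ by its interior. By compactness, there are open sets $B_a'\Subset B_a''\Subset B_a$ with
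\begin{equation}\label{eq:mass}
\sum_aN_a\nu(B_a')>\tfrac14\qquad\text{for all }\nu\in\cG'.
\end{equation}

\paragraph{The perturbation.}
Fix a smooth $1$-periodic function $\phi$ with $\phi(s)=s$ for $|s|\le1/4$. On the level $f^{n_a+j}B_a$, for $0\le j<m$, define
\[
h(x)=\exp_x\Bigl(\delta\,\chi(x)\,\phi\bigl(\vartheta(f^{-j}x)/\delta\bigr)\,v_j'(x)\Bigr).
\]
Here $\chi$ is a cutoff supported in that level and equal to one near $f^{n_a+j}\overline{B_a''}$, and $v_j'$ is a smooth approximation of $v_j$. Elsewhere let $h$ be the identity. Put $g=f\circ h$.

We let $v_j'\to v_j$, and let $\delta\to0$ fast enough. This produces a sequence $g_t\to f$ in $C^0$ with
\[
Dh=I+\chi\,\phi'\,v_j\otimes d(\vartheta\circ f^{-j})+o(1),\qquad\|D^2g_t\|\le C^m/\delta .
\]
So $d_{C^1}(g_t,f)<C_1\eps$. Since $v_j\in E^{cs}$, we also have $d_*(g_t,f)\to0$.

A map $I+v\otimes k$ with $v\in G$ preserves every subspace containing $G$. Thus the bundles $E^u\oplus G_1\oplus\dots\oplus G_i$ and $G_i\oplus\dots\oplus G_k$ of $f$ are $Dg_t$-invariant up to $o(1)$. By cone contraction, the corresponding bundles of $g_t$ converge to them. Hence $G_{g_t}\to G$ uniformly. In particular, $z_{g_t}-z\to0$ uniformly on $Y_{g_t}$ outside $m+L$ levels of each tower.

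Call $x\in B_a''$ \emph{successful} if $\vartheta(f^{n_a}x)/\delta$ is within $1/10$ of an integer. Let $\mathcal S_a$ be the set of these points. Along the $g_t$-orbit of such a point, let $s_j$ be the argument of $\phi$ at level $n_a+j$, minus that integer. While $|s_j|\le1/4$,
\[
s_{j+1}=s_j\bigl(1+d(\vartheta\circ f^{-j})(v_j)\bigr)+o(1).
\]
By the second condition in \eqref{eq:rankone}, $|s_j|<1/4$ throughout. So $\phi'=1$ along the orbit, and the derivative realizes the $(\eps,m)$-perturbation up to $o(1)$. By \eqref{eq:good}, for large $t$ and $x\in\mathcal S_a\cap Y_{g_t}$,
\begin{equation}\label{eq:success}
\zeta(Dg_t^{N_a}|_{G(x)})\le\sum_{j<N_a}z_{g_t}(g_t^jx)-\beta N_a+C(m+L).
\end{equation}

\paragraph{The proportion of successes.}
There is $c_0>0$, independent of $\eps$ and of the towers, such that for large $t$,
\begin{equation}\label{eq:fraction}
\nu_t(\mathcal S_a)\ge c_0\,\nu_t(B_a')\qquad\text{for all }\nu_t\in\cG(g_t).
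\end{equation}
To see this, consider a strong unstable ball of $g_t$ of radius $10\delta$ centered in $f^{n_a}B_a'$. During its preceding $n_a\ge n_0$ iterates, $g_t$ equals $f$. So its tangent planes are close to the bundle $E^u$ of $f$, and $d\vartheta$ has norm close to one on them. The set where $\vartheta/\delta$ is within $1/10$ of an integer thus fills a definite proportion of the concentric ball of radius $5\delta$.

The conditional densities of $\nu_t$ have bounded ratio on the larger ball. Indeed, the last $n_a$ iterates contribute a bounded amount to the logarithm of this ratio. They compare the Jacobians of the fixed map $f^{n_a}$ on two cone planes whose base points are $O(\delta)$ apart. The earlier iterates contribute at most $C^m\sum_{j>n_0}\lambda^{-j}\le1$. Now take, in each plaque, a maximal disjoint family of the smaller balls. The larger balls cover the trace of $f^{n_a}B_a'$, and \eqref{eq:fraction} follows.

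\paragraph{Conclusion.}
Put $c_1=\min\{1/20,\ c_0/(200r^3)\}$. Suppose that, along a subsequence, there are $\nu_t\in\cG(g_t,Y)$ with $Z(g_t,\nu_t)>(1-c_1)\Phi$. By Corollary~\ref{cor:usc}, we may assume $\nu_t\to\nu\in\cG(f,Y)$. The exceptional $m+L$ levels of the towers have total mass at most $(m+L)/n_0+o(1)$. So, for large $t$,
\[
Z(g_t,\nu_t)\le\int z_{g_t}\,d\nu_t\le\int z\,d\nu+c_1\Phi .
\]
In particular $\nu\in\cG'$.

Cut a long $g_t$-orbit into successful passages through the towers and the gaps between them. Use \eqref{eq:success} on the passages and \eqref{eq:subadd} on the gaps. Since $n_0$ is large, each passage gains at least $\beta N_a/2$. Integrating, and using \eqref{eq:fraction} and \eqref{eq:mass}, we get
\[
Z(g_t,\nu_t)\le\int z_{g_t}\,d\nu_t-\frac\beta2\sum_aN_a\nu_t(\mathcal S_a)
\le(1+c_1)\Phi-\frac{c_0\beta}8<(1-c_1)\Phi .
\]
This is a contradiction, so $g=g_t$ works for large $t$. \qed

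\section{Generic hyperbolicity of Gibbs $u$-states}\label{sec:B}

Let $\cR\subset\PH$ be the residual set of maps that satisfy Proposition~\ref{prop:BC} and are continuity points of $g\mapsto\cG(g,X)$ for every $X\in\mathcal X$. When invariant measures converge to an ergodic measure, most of their ergodic components do too. Hence:
\begin{itemize}
\item[(L)] If $\mu$ is an ergodic state of $f\in\cR$, then every $g$ sufficiently $C^1$-close to $f$ has an ergodic state $\mu_g$ that is close to $\mu$ and supported in a prescribed neighborhood of $\supp\mu$.
\end{itemize}
The set $\cR^\infty$ of Theorem~\ref{thm:C} is $C^1$-dense in $\PH$.

\subsection{Dominated hyperbolic states}

\begin{lemma}\label{lem:quasi}
Let $f\in\cR$ and let $\mu$ be a dominated hyperbolic state. Then $\supp\mu$ is a quasi-attractor, and it carries no other dominated hyperbolic state.
\end{lemma}

\begin{proof}
Let $\mu$ be homoclinically related to $p$. For $g\in\cR^\infty$ close to $f$, the state $\mu_g$ of (L) is an SRB measure. By Corollary~\ref{cor:stable} and Lemma~\ref{lem:hopf}, it is homoclinically related to $p_g$, and $W^u(p_g)\subset\supp\mu_g$. Letting $g\to f$ gives $\overline{W^u(p)}\subset\supp\mu$. The set $\supp\mu$ lies in the chain class of $p$. By Proposition~\ref{prop:BC}(i), this class lies in $\overline{W^u(p)}$. So the three sets coincide and form a quasi-attractor.

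Let $\mu'$ be another such state on this class, related to $p'$. We may assume $\dim W^u(p')\ge\dim W^u(p)$. By Proposition~\ref{prop:BC}(ii) and the inclination lemma, for $g\in\cR^\infty$ near $f$ the unstable manifolds of $\mu_g'$ meet $W^s(p_g)$ transversally. Lemma~\ref{lem:hopf} gives $\mu_g'=\mu_g$. Letting $g\to f$ gives $\mu'=\mu$.
\end{proof}

A perturbation could merge $\mu$ with other states into one ergodic measure with a zero exponent. The next lemma excludes this.

\begin{lemma}\label{lem:capture}
Let $f\in\cR$, and let $\mu$ be a dominated hyperbolic state with splitting $E\oplus F$ on $K=\supp\mu$. Assume that $\lambda_E^->0$ on $\cG(f,K)$. For every closed neighborhood $\cV$ of $\mu$, there is $\eps>0$ with the following property.

Let $g_j\in\cR^\infty$ tend to $f$ in $C^0$ and be $\eps$-close to $f$ in $C^1$ on some fixed neighborhood of $K$. Let $\nu_j$ be ergodic states of $g_j$ converging to $\nu\in\cG(f)$. If $\nu\ge a\mu$ for some $a>0$, then $\nu\in\cV$.
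\end{lemma}

\begin{proof}
Let $\mu$ be homoclinically related to $p\subset K$. Take $\cW$ from Lemma~\ref{lem:crossing}, with $\mathcal M=\cG(f,K)$. By (L) and Corollary~\ref{cor:stable}, we can shrink $\cW$ so that every $g\in\cW$ has an ergodic hyperbolic state $\mu_g\in\cV$ homoclinically related to $p_g$. We also require that $p_g$ stay in a compact neighborhood of $p$ containing no other full orbit of $f$. Choose $\eps$ so that $\cW$ contains the $2\eps$-ball about $f$.

Let $V$ be a trapping neighborhood of $K$, compactly contained in the given neighborhood. Interpolate between $g_j$ and $f$ with a fixed cutoff. Since $g_j\to f$ in $C^0$, for large $j$ this gives $\tilde g_j\in\cW$, equal to $g_j$ near $\overline V$, with $\tilde g_j\to f$ in $C^0$. The set $V$ is trapping for both maps.

Every trapping neighborhood of $K$ has positive $\nu_j$-measure for large $j$, and hence contains $\supp\nu_j$. So these supports accumulate only on $K$, and $\nu\in\cG(f,K)$. By Lemma~\ref{lem:crossing}, the unstable manifolds of $\nu_j$ meet $W^s(p_{\tilde g_j})$ transversally.

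We have $p_{\tilde g_j}\to p$, so $W^u(p_{\tilde g_j})\subset V$. Therefore $\mu_{\tilde g_j}$ is also supported in $V$. All these measures and intersections thus lie in the trapping region $V$, where $\tilde g_j=g_j$. In particular, $\nu_j$ and $\mu_{\tilde g_j}$ are states of $g_j\in\cR^\infty$, hence SRB measures. By Lemma~\ref{lem:hopf}, $\nu_j=\mu_{\tilde g_j}\in\cV$.
\end{proof}

Call an open set $V\subset U$ \emph{definite} for $g$ if $g(\overline V)\subset V$ and $\bigcap_ng^n(V)$ has a dominated splitting $E\oplus F$ with $\lambda_E^->0>\lambda_F^+$ on $\cG(g,\overline V)$. By Corollary~\ref{cor:usc}, for fixed $V$ this is an open condition on $g$. An ergodic state is \emph{regular} if it is supported in a definite set.

\begin{lemma}\label{lem:regular}
An ergodic state of $f\in\cR$ is regular if and only if it is dominated hyperbolic and is the only state on its support.
\end{lemma}

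\begin{proof}
All ergodic states in a definite set are dominated hyperbolic, so Lemma~\ref{lem:quasi} gives one implication. Conversely, let $\mu$ have the two properties. By Lemma~\ref{lem:quasi}, its support has arbitrarily small trapping neighborhoods. All states in a small one are close to $\mu$. By Corollary~\ref{cor:stable}, that neighborhood is definite.
\end{proof}

\subsection{Induction on dominated splittings}

An ergodic state has \emph{type} $\mathbf d=(d_1,\dots,d_k)$ if its support admits a dominated splitting \eqref{eq:type} with $\dim G_i=d_i$. A state may have several types, and every state has the coarsest type $(\dim E^{cs})$.

\begin{proposition}\label{prop:types}
For each $\mathbf d$ and for generic $f\in\PH$, every ergodic state of type $\mathbf d$ is regular.
\end{proposition}

\begin{proof}
We argue by induction and assume the result for all types strictly finer than $\mathbf d$. For the finest type this assumption is empty. Countably many pairs $(X,\cU)$, as in Section~\ref{sec:equal}, suffice to ensure that every state of type $\mathbf d$ of a map $f$ is supported in the interior of some $X$ with $f\in\cU$. We may therefore treat one pair at a time.

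\paragraph{Step 1.} \emph{Generically, a nonregular ergodic state of type $\mathbf d$ has a single exponent along each $G_i$.}

Fix $G=G_i$ of dimension at least two. Let $\Omega(g)$ be the union of the definite sets of $g$, and put
\[
\Phi(g)=\max\{Z(g,\nu):\nu\in\cG(g,X\setminus\Omega(g))\},\qquad\max\varnothing=0 .
\]
Since definiteness is open, this function is upper semicontinuous on $\cU$. Let $f$ be a continuity point that satisfies the induction hypothesis. We show that $\Phi(f)=0$.

If not, choose a number $\Phi>\Phi(f)$ with $(1-c_1)\Phi<\Phi(f)$. Given a small $\eps$, take $\ell$ from Proposition~\ref{prop:lower}. There is a finite union $V$ of definite sets such that the two assumptions of that proposition on $\cG(f,Y)$ hold for $Y=X\setminus V$. Otherwise, exhaust $\Omega(f)$ by such unions and pass to a limit. We obtain a state in $\cG(f,X\setminus\Omega(f))$ that either has $Z\ge\Phi$ or has a support over which $G$ is $\ell$-split. The first is impossible. In the second case its ergodic components have a finer type and are not regular, which is also impossible.

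By Corollary~\ref{cor:usc}, the two assumptions still hold for a smooth map $f'$ very close to $f$, and the sets making up $V$ remain definite. Apply Proposition~\ref{prop:lower} to $f'$, with a $C^0$-small perturbation supported away from $f'(\overline V)$. Those sets are still definite for the resulting map $g$. Hence $\Phi(g)\le(1-c_1)\Phi$. Since $\eps$ is arbitrary, this contradicts continuity at $f$.

\paragraph{Step 2.} \emph{Generically, no ergodic state of type $\mathbf d$ has all its exponents along some $G_i$ equal to zero.}

We use a second induction, and assume this for $G_1,\dots,G_{i-1}$. Let $\mathcal B$ be the set of maps in $\cR\cap\cU$ having an ergodic state, supported in the interior of $X$, whose exponents along $G_i$ all vanish. Suppose that $\mathcal B$ is dense in a nonempty open set $\cU'\subset\cU$. Take $f\in\cU'\cap\cR$ satisfying Step~1 and the present induction hypothesis. Define $\kappa$ using $G=G_i$. Take $\eps_0,C_0$ from Proposition~\ref{prop:shift}, for the set of chain recurrent points of $f$ lying in $X_f$.

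Call an ergodic $\mu\in\cG(f,X)$ \emph{negative} if $\kappa(f,\mu)<0$. A negative state is dominated hyperbolic. This is clear if it is regular. If it is not, it has one exponent along each $G_j$, which is nonzero for $j<i$ and negative for $j\ge i$. By Lemma~\ref{lem:quasi}, a chain class $K$ carries at most one negative state. When it exists we denote it by $\mu_K$, and then $K=\supp\mu_K$.

Lemma~\ref{lem:capture} applies to $\mu_K$. If $\mu_K$ is regular, it is the only state on $K$. If it is not, its expanding bundle is contained in $E^u\oplus G_1\oplus\dots\oplus G_{i-1}$. Any other ergodic state on $K$ fails to be dominated hyperbolic, so its exponent along some $G_j$ with $j\ge i$ is zero. By domination, its exponents along that sum are positive.

For each chain class $K$, choose $0<\eps_K<\eps_0$ so that the $C_0\eps_K$-ball about $f$ lies in $\cU'$. If $\mu_K$ exists, let $\cV_K$ be a closed neighborhood of it such that $\kappa(f,\cdot)<\kappa(f,\mu_K)/2$ on $\cV_K\cap\cG(f,X)$. In this case we also require that $C_0\eps_K$ be smaller than the constant of Lemma~\ref{lem:capture} for $\cV_K$, and that
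\begin{equation}\label{eq:epsK}
\eps_K^2<|\kappa(f,\mu_K)|/2 .
\end{equation}

We claim that $K$ has a neighborhood $V_K$ in which every negative state other than $\mu_K$ has $\kappa>-\eps_K^2/10$. Otherwise there are negative states $\xi_j\ne\mu_K$, with $\kappa\le-\eps_K^2/10$ and supports accumulating only on $K$, that converge to a state $\xi$. Since $\kappa(f,\xi)<0$, the state $\mu_K$ exists and $\xi\ge a\mu_K$ for some $a>0$. By (L), $\xi$ is also a limit of ergodic states of maps in $\cR^\infty$ tending to $f$ in $C^1$. Lemma~\ref{lem:capture} then applies with every $\cV$ and gives $\xi=\mu_K$. By Corollary~\ref{cor:stable}, $\xi_j$ is carried by the class $K$ for large $j$. This contradicts the uniqueness of $\mu_K$ and proves the claim.

Partition the chain recurrent set into finitely many open and closed unions of classes, each contained in some $V_K$. Let $K_1,\dots,K_s$ be their intersections with $X_f$, and let $\eps_l$ be the corresponding numbers $\eps_K$. Proposition~\ref{prop:shift} gives nonempty open sets $\cW_j\subset\cU'$. Each of them meets $\mathcal B$. By (L), there are $g_j\in\cW_j\cap\cR^\infty$ and ergodic states $\nu_j\in\cG(g_j,X)$ with $\kappa(g_j,\nu_j)\to0$.

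Along a subsequence, $\nu_j\to\nu$ and the supports accumulate in a single chain class, hence in a single $K_l$. Let $K$ be the class for which we chose $K_l\subset V_K$ and $\eps_l=\eps_K$. By Proposition~\ref{prop:shift}, $\nu\in\cG(f,K_l)$ and
\begin{equation}\label{eq:window}
-\eps_K^2\le\kappa(f,\nu)\le-\eps_K^2/8 .
\end{equation}
The upper bound and the claim show that $\mu_K$ exists and that $\nu\ge a\mu_K$ for some $a>0$. In particular $K\subset K_l$, so $g_j$ is $C_0\eps_K$-close to $f$ on a fixed neighborhood of $K$. Lemma~\ref{lem:capture} gives $\nu\in\cV_K$. By \eqref{eq:epsK}, $\kappa(f,\nu)<-\eps_K^2$, contrary to \eqref{eq:window}. Hence $\mathcal B$ is nowhere dense, and Step~2 follows.

\paragraph{Step 3.}
By Steps 1 and 2, for generic $f$ every ergodic state $\mu$ of type $\mathbf d$ is dominated hyperbolic. All ergodic states on $\supp\mu$ also have type $\mathbf d$. By Lemma~\ref{lem:quasi}, they all equal $\mu$. By Lemma~\ref{lem:regular}, $\mu$ is regular.
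\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Apply Proposition~\ref{prop:types} to the coarsest type. For generic $f\in\cR$, every ergodic state is regular. By Lemmas~\ref{lem:quasi} and~\ref{lem:regular}, each is dominated hyperbolic, and its support is a quasi-attractor that carries no other state. In particular, the supports are pairwise disjoint.

Suppose that there are infinitely many distinct ergodic states $\mu_j$. Along a subsequence, they converge to a state $\mu$ and their supports accumulate in one chain class $K$. Then $\mu$ is the unique state on $K$, and $K=\supp\mu$. By Corollary~\ref{cor:stable}, $\mu_j$ is carried by $K$ for large $j$, which is a contradiction. So there are finitely many ergodic states $\mu_1,\dots,\mu_s$.

Every small trapping neighborhood of a quasi-attractor in $\Lambda_f$ carries a state, by Proposition~\ref{prop:CYZ}(i). Passing to a limit, the quasi-attractor itself carries one. It is therefore one of the sets $\supp\mu_l$.

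Finally, almost every $x\in B(\Lambda_f)$ has $\pw(x)\subset\cG(f)$. Its $\omega$-limit set lies in one chain class, so $\pw(x)=\{\mu_l\}$ for some $l$. In particular, $\Basin(\mu_l)$ has full volume in a small trapping neighborhood of $\supp\mu_l$, and $\mu_l$ is physical. \qed

\section{Consequences and limitations}\label{sec:final}

Theorem~\ref{thm:B} has a topological consequence, which for a one-dimensional center is due to Crovisier and Potrie \cite{CP}.

\begin{corollary}
For $C^1$-generic $f\in\PH$, every nonempty compact invariant subset of $\Lambda_f$ that is a union of strong unstable leaves contains a quasi-attractor.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:CYZ}(iii) and the Borel--Cantelli lemma, almost every point $x$ of an unstable disk has $\pw(x)\subset\cG(f)$. So the set carries an ergodic state, and Theorem~\ref{thm:B} applies.
\end{proof}

A transitive $C^\infty$ Anosov diffeomorphism has a unique SRB measure. Theorem~\ref{thm:C} thus shows that a $C^\infty$-generic one has a unique Gibbs $u$-state for any dominated strong unstable subbundle, in every dimension.

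The hypothesis $E^u\ne0$ cannot be omitted from the generic finiteness of physical measures. In dimension at least three, there are $C^1$-open sets whose generic elements have infinitely many sinks \cite{BD}.

We do not prove that the conclusion of Theorem~\ref{thm:A} is $C^r$-dense for $r>1$. The perturbations in Propositions~\ref{prop:shift} and~\ref{prop:lower}, like the connecting lemma, are small only in $C^1$. We also do not address the stochastic stability asked for in Palis' conjecture.

\begin{thebibliography}{99}\small
\bibitem{ABC} F. Abdenur, C. Bonatti, S. Crovisier, Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms, \emph{Israel J. Math.} 183 (2011).
\bibitem{ABCDW} F. Abdenur, C. Bonatti, S. Crovisier, L. D\'iaz, L. Wen, Periodic points and homoclinic classes, \emph{Ergodic Theory Dynam. Systems} 27 (2007).
\bibitem{ALOS} S. Alvarez, M. Leguil, D. Obata, B. Santiago, Rigidity of $u$-Gibbs measures near conservative Anosov diffeomorphisms on $\mathbb T^3$, arXiv:2208.00126.
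\bibitem{ABV} J. Alves, C. Bonatti, M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding, \emph{Invent. Math.} 140 (2000).
\bibitem{AV} M. Andersson, C. V\'asquez, Statistical stability of mostly expanding diffeomorphisms, \emph{Ann. Inst. H. Poincar\'e C} 37 (2020).
\bibitem{ACW} A. Avila, S. Crovisier, A. Wilkinson, Diffeomorphisms with positive metric entropy, \emph{Publ. Math. IH\'ES} 124 (2016).
\bibitem{BB} A. Baraviera, C. Bonatti, Removing zero Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 23 (2003).
\bibitem{Bochi} J. Bochi, Generic linear cocycles over a minimal base, \emph{Studia Math.} 218 (2013).
\bibitem{BoV} J. Bochi, M. Viana, The Lyapunov exponents of generic volume-preserving and symplectic maps, \emph{Ann. of Math.} 161 (2005).
\bibitem{BC} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} 158 (2004).
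\bibitem{BD} C. Bonatti, L. D\'iaz, Connexions h\'et\'eroclines et g\'en\'ericit\'e d'une infinit\'e de puits et de sources, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 32 (1999).
\bibitem{BDV} C. Bonatti, L. D\'iaz, M. Viana, \emph{Dynamics Beyond Uniform Hyperbolicity}, Springer, 2005.
\bibitem{BV} C. Bonatti, M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly contracting, \emph{Israel J. Math.} 115 (2000).
\bibitem{Burguet} D. Burguet, SRB measures for partially hyperbolic systems with one-dimensional center subbundles, preprint.
\bibitem{CM} Y. Cao, Z. Mi, Physical measures for partially hyperbolic systems with $u$-definite subbundles, arXiv:2610.24743.
\bibitem{COSY} P. Carrasco, D. Obata, R. Saghin, J. Yang, Expanding on average diffeomorphisms, arXiv:2610.25559.
\bibitem{CY} W. Cowieson, L.-S. Young, SRB measures as zero-noise limits, \emph{Ergodic Theory Dynam. Systems} 25 (2005).
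\bibitem{Cro} S. Crovisier, Partial hyperbolicity far from homoclinic bifurcations, \emph{Adv. Math.} 226 (2011).
\bibitem{COP} S. Crovisier, D. Obata, M. Poletti, Uniqueness of $u$-Gibbs measures for hyperbolic skew products on $\mathbb T^4$, arXiv:2209.09151.
\bibitem{CP} S. Crovisier, R. Potrie, Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms, arXiv:2607.04496.
\bibitem{CPS} S. Crovisier, R. Potrie, M. Sambarino, Finiteness of partially hyperbolic attractors with one-dimensional center, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).
\bibitem{CYZ} S. Crovisier, D. Yang, J. Zhang, Empirical measures of partially hyperbolic attractors, \emph{Comm. Math. Phys.} 375 (2020); arXiv:1811.12472.
\bibitem{DVY} D. Dolgopyat, M. Viana, J. Yang, Geometric and measure-theoretical structures of maps with mostly contracting center, \emph{Comm. Math. Phys.} 341 (2016).
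\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{HYY} Y. Hua, F. Yang, J. Yang, A new criterion of physical measures for partially hyperbolic diffeomorphisms, \emph{Trans. Amer. Math. Soc.} 373 (2020).
\bibitem{Katz} A. Katz, Measure rigidity of Anosov flows via the factorization method, \emph{Geom. Funct. Anal.} 33 (2023).
\bibitem{LY} F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms I, \emph{Ann. of Math.} 122 (1985).
\bibitem{Palis} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, \emph{Ast\'erisque} 261 (2000).
\bibitem{PS} Ya. Pesin, Ya. Sinai, Gibbs measures for partially hyperbolic attractors, \emph{Ergodic Theory Dynam. Systems} 2 (1982).
\bibitem{Qiu} H. Qiu, Existence and uniqueness of SRB measure on $C^1$ generic hyperbolic attractors, \emph{Comm. Math. Phys.} 302 (2011).
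\bibitem{HHTU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi, R. Ures, Uniqueness of SRB measures for transitive diffeomorphisms on surfaces, \emph{Comm. Math. Phys.} 306 (2011).
\bibitem{SW} M. Shub, A. Wilkinson, Pathological foliations and removable zero exponents, \emph{Invent. Math.} 139 (2000).
\bibitem{Tsujii} M. Tsujii, Physical measures for partially hyperbolic surface endomorphisms, \emph{Acta Math.} 194 (2005).
\bibitem{TZ} M. Tsujii, Z. Zhang, Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow, arXiv:2604.18891.
\bibitem{VY} M. Viana, J. Yang, Physical measures and absolute continuity for one-dimensional center direction, \emph{Ann. Inst. H. Poincar\'e C} 30 (2013).
\bibitem{Yang} J. Yang, Entropy along expanding foliations, \emph{Adv. Math.} 389 (2021); arXiv:1601.05504.
\bibitem{Yomdin} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).
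\end{thebibliography}
\end{document}
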